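\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ptr}{\operatorname{Tr}_2}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}
\title{On Radial Isotropic Position for Subspaces and Operators:\\ Strongly Polynomial and Parallel Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Radial isotropic position, its analogue for subspaces (the geometric position of a Brascamp--Lieb datum), and matrix scaling are special cases of \emph{operator scaling}. For matrices and for vectors, strongly polynomial algorithms are known. For subspaces and for operators, the number of operations in all algorithms known to us depends on the bit length or the conditioning of the input.

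We give a deterministic strongly polynomial algorithm for operator scaling. It reaches accuracy $\eps$ in a number of arithmetic operations that is polynomial in the dimensions and in $\log(1/\eps)$. We also show that operator scaling to inverse polynomial accuracy is in RNC, which appears to be new even for the radial isotropic position of vectors.

Both results come from one formula. Tensor the input with fixed, slightly tall matrices, invert the resulting Gram matrix, and take a partial trace. With Gaussian matrices the outcome is already an accurate scaling. With explicit Hankel matrices it is a scaling up to a factor that depends only on the dimensions, and a semidefinite program of bounded precision corrects this factor.
\end{abstract}

\section{Introduction}

Nonzero vectors $x_1,\dots,x_n\in\R^d$ are in \emph{radial $c$-isotropic position}, for positive weights $c_i$, when $\sum_i c_i\,x_ix_i^T/|x_i|^2=I$. The left-hand side is a weighted sum of projections onto lines, so the notion makes sense for subspaces of any dimension. We write $P_V$ for the orthogonal projection onto $V$.

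\begin{definition}\label{def:rad}
{\bf Radial $c$-isotropy for subspaces.} Let $V_1,\dots,V_n\subseteq\R^d$ be nonzero subspaces, with weights $c_i>0$ such that $\sum_ic_i\dim V_i=d$. An invertible map $T$ puts them in \emph{$\eps$-approximate radial $c$-isotropic position} if $\|\sum_ic_iP_{TV_i}-I\|\le\eps$. The weights are \emph{feasible} if
\begin{equation}\label{eq:bl}
\sum_i c_i\dim(P_{V_i}U)\ge\dim U\qquad\text{for every subspace }U\subseteq\R^d .
\end{equation}
\end{definition}

Condition \eqref{eq:bl} describes the Brascamp--Lieb polytope \cite{BCCT}, which for lines is the basis polytope of Barthe's theorem \cite{Bar}. It holds exactly when $T$ exists for every $\eps>0$. We work with a more general problem, due to Gurvits \cite{Gur}.

\begin{definition}\label{def:op}
{\bf Operator scaling.} Let $A=(A_1,\dots,A_m)$ be real $p\times d$ matrices. A pair of invertible matrices $(L,R)$ is an \emph{$\eps$-scaling} of $A$ if the matrices $B_k=LA_kR$ satisfy
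\[
(1-\eps)I\preceq\sum_kB_k^TB_k\preceq(1+\eps)I\qquad\text{and}\qquad\sum_kB_kB_k^T\preceq(1+\eps)I .
\]
The tuple is \emph{feasible} if $\dim\sum_kA_kU\ge\dim U$ for every subspace $U\subseteq\R^d$.
\end{definition}

Feasibility forces $p\ge d$, which we assume from now on. The standard case is $p=d$. There, comparing traces gives $\|\sum_kB_kB_k^T-I\|\le2d\eps$, so an $\eps$-scaling is nearly doubly stochastic. We put
\[
\cA(Y)=\sum_kA_kYA_k^T,\qquad\cA^*(X)=\sum_kA_k^TXA_k ,
\]
and define $\cB,\cB^*$ likewise for a tuple $B$. For $p=d$, the \emph{capacity} of $A$ is $\capa(A)=\inf_{Y\succ0}\det\cA(Y)/\det Y$.

\paragraph{Applications.}
These scalings are used for (i) lower bounds on sign rank \cite{For}, (ii) robust subspace recovery \cite{HM}, (iii) point location and the learning of halfspaces \cite{HKLM,DTK}, (iv) Brascamp--Lieb constants \cite{GGOW18}, and (v) noncommutative identity testing \cite{GGOW20}. The input can be arbitrarily close to a degenerate configuration, and the main algorithmic question is what this costs.

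\paragraph{Earlier algorithms.}
Artstein-Avidan, Kaplan and Sharir \cite{AKS}, whose paper is our starting point, analyze gradient descent for vectors. Their bounds depend on how deep $c$ lies in the basis polytope, and they set aside subspaces of higher dimension. The almost linear algorithm of Jambulapati, Li and Tian \cite{JLT} also depends on a condition number.

An algorithm is \emph{strongly polynomial} if its number of arithmetic operations and comparisons is polynomial in the number of input entries (and here in the accuracy parameter), and, on rational input, all intermediate numbers have polynomial bit length. Linial, Samorodnitsky and Wigderson \cite{LSW} gave such an algorithm for matrix scaling. For vectors, Diakonikolas, Tzamos and Kane \cite{DTK} gave one that is polynomial in $1/\eps$, and Dadush and Ramachandran \cite{DR} gave one that is polynomial in $\log(1/\eps)$. In these problems at least one side is scaled by a diagonal matrix, and progress is made by rescaling a subset of a finite index set.

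For operators, both sides range over a full linear group. Garg, Gurvits, Oliveira and Wigderson \cite{GGOW20,GGOW18} obtained time polynomial in the bit length and in $1/\eps$. Allen-Zhu et al.\ \cite{AGLOW} improved $1/\eps$ to $\log(1/\eps)$; see also \cite{BFGOWW}. To our knowledge, the existence of a strongly polynomial algorithm has remained open, even with polynomial dependence on $1/\eps$. We also know of no earlier algorithm of polylogarithmic depth that reaches inverse polynomial accuracy, even for vectors.

\paragraph{Our results.}
A \emph{blow-up} of $A$ is a matrix $M=\sum_kA_k\otimes G_k$. We take the $G_k$ with $\ell$ columns and slightly more than $\ell$ rows. For $W$ acting on $\R^d\otimes\R^\ell$, the \emph{partial trace} is the $d\times d$ matrix $\ptr W=\sum_j(I\otimes e_j)^TW(I\otimes e_j)$. Both of our algorithms begin by computing
\[
\ptr\,(M^*M)^{-1}
\]
for matrices $G_k$ that do not depend on the entries of $A$.

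\paragraph{The first technique, using explicit blow-ups.}
\begin{thm}\label{thm:strong}
There is a deterministic strongly polynomial algorithm that, given $A$ and $0<\eps<1$, either reports correctly that $A$ is infeasible or outputs an $\eps$-scaling of $A$. It performs $(pm\log(2/\eps))^{O(1)}$ arithmetic operations and comparisons.
\end{thm}

The proof has two main steps.

\smallskip\noindent{\bf (1)} Section~\ref{sec:path} constructs a path of regularized scalings, indexed by $\delta>0$. Its speed is at most $4p^3/\delta$, whatever the input.

\smallskip\noindent{\bf (2)} Section~\ref{sec:explicit} gives explicit $G_k$ for which the partial trace is within a factor $2^{(pm)^{O(1)}}$ of the start of this path, in the positive definite order. The rest of the path is then short enough for the input to be rounded.

\paragraph{The second technique, using random blow-ups.}
With Gaussian $G_k$, no correction is needed.

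\begin{thm}\label{thm:par}
There is an absolute constant $C$ for which the following holds. Let $A$ be feasible, let $0<\eps<1$, let $q\ge\max\{4d,8/\eps\}$ be an integer, and let $\ell\ge(pq)^C$ be a multiple of $q$. Let the $G_k$ be $(1+1/q)\ell\times\ell$ matrices with independent centered complex Gaussian entries of variance $1/\ell$, and put
\[
\widehat Y=\tfrac1\ell\operatorname{Re}\ptr(M^*M)^{-1},\qquad\widehat X=(I+\cA(\widehat Y))^{-1}.
\]
With probability at least $2/3$, the pair $(\widehat X^{1/2},\widehat Y^{1/2})$ is an $\eps/2$-scaling of $A$. Consequently, for rational $A$, an $\eps$-scaling can be computed by a randomized circuit whose size is polynomial, and whose depth is polylogarithmic, in the input length and $1/\eps$.
\end{thm}

\begin{cor}\label{cor:rad}
Given bases of $V_1,\dots,V_n$ and feasible weights, a map into $\eps$-approximate radial $c$-isotropic position can be computed
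\begin{itemize}
\item[(a)] by a deterministic strongly polynomial algorithm, in $(ndN\log(2/\eps))^{O(1)}$ operations, if the weights have common denominator $N$;
\item[(b)] for arbitrary weights, by a deterministic strongly polynomial algorithm in $(nd/\eps)^{O(1)}$ operations, and in RNC when $1/\eps$ is polynomially bounded.
\end{itemize}
\end{cor}

\begin{cor}\label{cor:cap}
For $p=d$, the capacity can be approximated within a factor $1+\eps$, with the resources of either Theorem~\ref{thm:strong} or Theorem~\ref{thm:par}.
\end{cor}

For vectors, the proof of Corollary~\ref{cor:rad} yields a closed formula. Let $G_i$ be independent Gaussian matrices with $\ell$ columns and slightly more than $c_i\ell$ rows. Then the square root of
\[
\operatorname{Re}\ptr\Bigl(\sum_ix_ix_i^T\otimes G_i^*G_i\Bigr)^{-1}
\]
puts the vectors in approximate radial $c$-isotropic position, for a polynomially large $\ell$ that is independent of their conditioning.

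\paragraph{Other approaches, and the ideas we borrow.}
Blow-ups were used to decide feasibility by Ivanyos, Qiao and Subrahmanyam \cite{IQS} and by Derksen and Makam \cite{DM}. Their methods do not produce a scaling. Our explicit construction uses the Wronskian argument of Guruswami and Kopparty \cite{GK} for subspace designs, in a form close to the dimension expanders of \cite{FG}. The idea of using such designs as explicit blow-ups is from the work of Chatterjee, Ghosh, Gurjar, Raj and Thierauf \cite{CGGRT} on matching in NC. We claim no novelty for the resulting rank test. What we add is its quantitative form and the extraction of a scaling from it.

Our regularized equations are a matrix Dyson equation from random matrix theory. Mai and Speicher \cite{MS} related the corresponding free model to the capacity. We use a theorem of Haagerup and Thorbj{\o}rnsen \cite{HT} and the standard Gaussian resolvent method. The new point is that the necessary matrix size does not depend on the input. Finally, the linearization by a Schur complement in Section~\ref{sec:strong} is familiar from Riccati equations.

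\paragraph{Summary of the contribution and its limits.}
\ \par\smallskip\noindent{\bf (1)} Operator scaling is solved to high precision in deterministic strongly polynomial time.

\smallskip\noindent{\bf (2)} At inverse polynomial accuracy it reduces to one random matrix inversion, and so lies in RNC.

\smallskip\noindent{\bf (3)} The polynomials are large and we have not optimized them. We do not derandomize the parallel algorithm. Corollary~\ref{cor:rad}(a) is polynomial in $N$ rather than in $\log N$, so for lines it does not supersede \cite{DR}, which allows arbitrary weights.

\section{Regularized scalings: Existence and properties}\label{sec:path}

For positive definite matrices we write $P\approx_KQ$ when $Q/K\preceq P\preceq KQ$. The $u$-th largest eigenvalue is $\lambda_u$, taken to be $0$ if $u$ exceeds the size of the matrix. In this section $A$ is feasible.

Let $0<\delta\le\delta_0:=1/(2d)$. A pair $(X,Y)$ of positive definite matrices is \emph{$\delta$-balanced} if
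\begin{equation}\label{eq:dyson}
X^{-1}=I+\cA(Y),\qquad Y^{-1}=(1+\delta)\cA^*(X).
\end{equation}
Its \emph{normalized tuple} $B_k=X^{1/2}A_kY^{1/2}$ satisfies
\begin{equation}\label{eq:norm}
\cB(I)=I-X,\qquad\cB^*(I)=\frac{I}{1+\delta},\qquad0\prec X\preceq I .
\end{equation}

\begin{lem}\label{lem:path}
There are $\delta$-balanced pairs $(X_\delta,Y_\delta)$, for $0<\delta\le\delta_0$, such that, with $\gamma=4p^3$,
\[
X_\delta\approx_{(\delta'/\delta)^\gamma}X_{\delta'}\quad\text{and}\quad Y_\delta\approx_{(\delta'/\delta)^\gamma}Y_{\delta'}\qquad\text{whenever }\delta\le\delta' .
\]
\end{lem}

\begin{proof}
Put $\rho=1+\delta$. The balanced pairs correspond to the critical points of
\[
f(Y)=\rho\log\det(I+\cA(Y))-\log\det Y .
\]
By feasibility and compactness, there is $a>0$ such that $\lambda_{\dim U}(\cA(P_U))\ge a$ for all nonzero $U$. Taking $U$ to be spanned by the top $u$ eigenvectors of $Y$ gives $\lambda_u(\cA(Y))\ge a\lambda_u(Y)$. Hence
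\[
f(Y)\ge\sum_{u\le d}\bigl[\rho\log(1+a\lambda_u(Y))-\log\lambda_u(Y)\bigr].
\]
Each term is bounded below and tends to infinity as $\lambda_u(Y)$ tends to $0$ or $\infty$. So $f$ attains its minimum, and a balanced pair exists.

Fix any balanced pair. Let $D$ be a symmetric $d\times d$ matrix, and put $E=\cB(D)$. Expanding the squares and using \eqref{eq:norm}, we get
\begin{equation}\label{eq:dir}
\tfrac1\rho\langle D,D-\rho\cB^*\cB(D)\rangle=\tfrac1\rho\tr D^2-\tr E^2=\sum_k\|EB_k-B_kD\|_F^2+\tr(XE^2).
\end{equation}
Use orthonormal eigenbases of $E$ and $D$, with eigenvalues $\alpha_i$ and $\beta_j$, and put $w_{ij}=\sum_k(B_k)_{ij}^2$. The right-hand side becomes $\sum_{i,j}w_{ij}(\alpha_i-\beta_j)^2+\sum_iX_{ii}\alpha_i^2$. The row sums of $w$ are $1-X_{ii}$, and its column sums are $1/\rho$.

Changing the sign of $D$ if necessary, assume that $\max_j\beta_j=\|D\|>0$. Some open subinterval of $[0,\|D\|]$ of length $\|D\|/(2p)$ contains no $\alpha_i$ and no $\beta_j$. Let $S$ and $J$ index the $\alpha_i$ and the $\beta_j$ above this interval, so $1\le|J|\le d$. The row and column sums give
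\[
w(S,J^c)+w(S^c,J)+\sum_{i\in S}X_{ii}\ \ge\ \bigl|\,|S|-|J|/\rho\,\bigr|\ \ge\ \delta/\rho .
\]
The last inequality is clear if $|S|\ge|J|$. Otherwise $|J|/\rho-|S|\ge1-d\delta\ge1/2$. Each weight on the left is multiplied in \eqref{eq:dir} by at least $\|D\|^2/(4p^2)$. Therefore
\begin{equation}\label{eq:gap}
\langle D,D-\rho\cB^*\cB(D)\rangle\ge\frac{\delta}{4p^2}\|D\|^2 .
\end{equation}

Now linearize the equation $\rho\cA^*((I+\cA(Y))^{-1})=Y^{-1}$. With $dY/d\delta=Y^{1/2}DY^{1/2}$, it reads $D-\rho\cB^*\cB(D)=-I/\rho$. By \eqref{eq:gap} and the implicit function theorem, every balanced pair lies on a smooth local branch. On this branch $\delta\|D\|^2/(4p^2)\le|\tr D|\le p\|D\|$, that is, $\|D\|\le\gamma/\delta$. Thus
\[
\Bigl|\frac{d}{d\delta}\log y^TYy\Bigr|\le\frac\gamma\delta\qquad\text{for all }y\ne0 .
\]
On compact ranges of $\delta$, this keeps $Y$ in a compact subset of the positive definite cone, so the branch extends over $(0,\delta_0]$. Integration gives the claim for $Y$, and the first equation of \eqref{eq:dyson} transfers it to $X$.
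\end{proof}

The normalized tuple satisfies the feasibility inequalities with a margin. Put $\tau=1/(8p^2)$.

\begin{lem}\label{lem:hall}
Let $(X,Y)$ be $\delta_0$-balanced, with normalized tuple $B$.
\begin{itemize}
\item[(i)] If $U\subseteq\R^d$ has dimension $u\ge1$, then $\lambda_u(\cB(P_U))\ge\tau$.
\item[(ii)] If $V\subseteq\R^p$ has dimension $v\ge1$, then $\tr(XP_V)\ge\tau$ or $\lambda_{v+1}(\cB^*(P_V))\ge\tau$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We have $\cB(P_U)\preceq I$, and its trace is $u/(1+\delta_0)\ge u-1/2$. So the eigenvalues after the first $u-1$ sum to at least $1/2$.

(ii) We have $\cB^*(P_V)\preceq I/(1+\delta_0)$, and its trace is $v-\tr(XP_V)$. If $\tr(XP_V)<\tau\le\delta_0/4$, the eigenvalues after the first $v$ sum to at least $\delta_0/(1+\delta_0)-\delta_0/4\ge\delta_0/4\ge p\tau$.
\end{proof}

\section{Scaling and explicit blow-ups}\label{sec:explicit}

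Put
\[
\mu=2(m+1)p,\qquad\ell=3p\mu,\qquad s=\ell+\mu,\qquad\Pi(t)=\prod_{k=0}^m(t-k)^s .
\]
For $a,b\le s$ and $1\le k\le m$, let $G_k^{b,a}$ be the $b\times a$ Hankel matrix with entries
\[
(G_k^{b,a})_{\alpha\beta}=\Res_{t=k}\frac{t^{\alpha+\beta}}{\Pi(t)},\qquad0\le\alpha<b,\quad0\le\beta<a .
\]
The entries are rationals of bit length $s^{O(1)}$, computable in time $s^{O(1)}$. Note that $(G_k^{b,a})^T=G_k^{a,b}$, and that deleting final columns gives another matrix of the same family.

In this section $x\lesssim y$ means $x\le2^{s^C}y$ for an absolute constant $C$. We identify $\R^a$ with the polynomials of degree less than $a$, and $|f|$ is the Euclidean norm of the coefficients. Hermite interpolation with $s^{O(1)}$ conditions at the nodes $0,\dots,m$ has norm $\lesssim1$. Indeed, it inverts a nonsingular integer matrix of size $s^{O(1)}$ whose entries are $\lesssim1$.

We use the following quantitative form of the nonvanishing of the Wronskian $\Wr(f_1,\dots,f_r)=\det(f_i^{(j-1)})$. It is proved in Appendix~\ref{app:wr}.

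\begin{lem}\label{lem:wr}
Let $f_1,\dots,f_r$ have degree less than $D$, where $D\ge2$. Let $P^*$ be the largest absolute value of an $r\times r$ minor of their coefficient matrix. Then $|\Wr(f_1,\dots,f_r)|\ge2^{-D^{O(1)}}P^*$.
\end{lem}

\subsection{Robust expansion}

\begin{lem}\label{lem:exp}
Let $a+\mu\le b\le s$, and let $F\subseteq\R^a$ have dimension $u$, where $1\le u\le p$. Define $\Gamma:F^m\to\R^b$ by $\Gamma(f^1,\dots,f^m)=\sum_kG_k^{b,a}f^k$. Then every $u$-dimensional subspace of $F^m$ contains a unit vector $\varphi$ with $|\Gamma\varphi|\gtrsim1$.
\end{lem}

\begin{proof}
Let $\varphi_i=(f_i^1,\dots,f_i^m)$, for $i=1,\dots,u$, be an orthonormal basis of the subspace. Put $f_i^0=0$ and $\theta=\max_i|\Gamma\varphi_i|$. We show that $\theta\gtrsim1$.

Let $\hat q_i$ be the polynomial of degree less than $(m+1)s$ with $\hat q_i\equiv f_i^k\pmod{(t-k)^s}$ for $k=0,\dots,m$. Then $|\hat q_i|\lesssim1$. The $\alpha$-th entry of $\Gamma\varphi_i$ is the sum of all finite residues of $t^\alpha\hat q_i/\Pi$. This sum is the coefficient of $t^{-\alpha-1}$ in the expansion of $\hat q_i/\Pi$ at infinity. Multiplying the expansion by $\Pi$, we see that the coefficients of $\hat q_i$ in degrees at least $(m+1)s-b$ are $\lesssim\theta$. Delete them, and call the result $q_i$. Then $\deg q_i<(m+1)s-b$, and
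\begin{equation}\label{eq:taylor}
\text{the first $s$ Taylor coefficients of $q_i-f_i^k$ at $k$ are $\lesssim\theta$,}\qquad k=0,\dots,m .
\end{equation}
Let $f_1,\dots,f_u$ be an orthonormal basis of $F$, and put $W=\Wr(f_1,\dots,f_u,q_1,\dots,q_u)$. We bound $|W|$ from both sides.

\smallskip\noindent\emph{Lower bound.}
Let $f=\sum_jx_jf_j$ and $g=f+\sum_iy_iq_i$, where $|(x,y)|=1$. A polynomial of degree less than $s$ is determined by its first $s$ Taylor coefficients at any node. So \eqref{eq:taylor} gives
\[
\Bigl|f+\sum_iy_if_i^k\Bigr|\lesssim|g|+\theta,\qquad k=0,\dots,m .
\]
The case $k=0$ gives $|x|\lesssim|g|+\theta$. The other cases then give $|y|=|\sum_iy_i\varphi_i|\lesssim|g|+\theta$. Hence $1\lesssim|g|+\theta$ for all unit $(x,y)$. Either $\theta\gtrsim1$ and we are done, or the coefficient matrix of our $2u$ polynomials has least singular value $\gtrsim1$. In the latter case the Cauchy--Binet formula gives a maximal minor $\gtrsim1$, and Lemma~\ref{lem:wr} gives $|W|\gtrsim1$.

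\smallskip\noindent\emph{Upper bound.}
Fix $k$. Since $f_i^k\in F$, we may replace each $q_i$ in $W$ by $q_i-f_i^k$. By \eqref{eq:taylor}, this polynomial is within distance $\lesssim\theta$ of a multiple of $(t-k)^s$. If we substitute these $u$ multiples, the Wronskian changes by $\lesssim\theta$. It also becomes divisible by $(t-k)^{u(s-2u)}$, because only derivatives of order less than $2u$ occur. So the first $u(s-2u)$ Taylor coefficients of $W$ at each of the $m+1$ nodes are $\lesssim\theta$. On the other hand, since $b-a\ge2(m+1)u$,
\[
\deg W<ua+u\bigl((m+1)s-b\bigr)\le(m+1)u(s-2u).
\]
Hermite interpolation gives $|W|\lesssim\theta$. Together with the lower bound, this yields $\theta\gtrsim1$.
\end{proof}

\begin{lem}\label{lem:inj}
Let $p\le a$ and $a+\mu\le b\le s$. Let $C_1,\dots,C_m$ be matrices of a common size with $r\le p$ columns, and let $E$ be a matrix with $r$ columns, all of norm at most $1$. Suppose that every subspace $U\subseteq\R^r$ of dimension $u\ge1$ satisfies
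\[
\lambda_u\Bigl(\sum_kC_kP_UC_k^T\Bigr)\ge\tau\qquad\text{or}\qquad\|EP_U\|_F^2\ge\tau .
\]
Put $M_C=\sum_kC_k\otimes G_k^{b,a}$. Then $|z|\lesssim|M_Cz|+|(E\otimes I)z|$ for all $z\in\R^r\otimes\R^a$.
\end{lem}

\begin{proof}
Write the singular value decomposition $z=\sum_{j\le r}\sigma_jv_j\otimes f_j$, with $\sigma_1\ge\dots\ge\sigma_r\ge\sigma_{r+1}:=0$. Put $\zeta=|M_Cz|+|(E\otimes I)z|$. It suffices to prove
\[
\sigma_u\lesssim\zeta+\sigma_{u+1},\qquad u=1,\dots,r,
\]
since chaining these $r\le s$ inequalities gives $\sigma_1\lesssim\zeta$.

Fix $u$ with $\sigma_u>0$. Let $z'$ be the sum of the first $u$ terms. Let $U$ and $F$ be the spans of $v_1,\dots,v_u$ and of $f_1,\dots,f_u$. We have $|M_Cz'|+|(E\otimes I)z'|\lesssim\zeta+\sigma_{u+1}$, so it remains to show that the left-hand side is $\gtrsim\sigma_u$.

If $\|EP_U\|_F^2\ge\tau$, then $|(E\otimes I)z'|^2=\sum_{j\le u}\sigma_j^2|Ev_j|^2\ge\tau\sigma_u^2$. Otherwise, for $w$ in the span of the top $u$ eigenvectors of $\sum_kC_kP_UC_k^T$, put
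\[
\varphi(w)=\Bigl(\sum_{j\le u}\sigma_j\langle w,C_kv_j\rangle f_j\Bigr)_{k=1}^m\in F^m .
\]
Then $|\varphi(w)|^2\ge\tau\sigma_u^2|w|^2$ and $\Gamma\varphi(w)=(w^T\otimes I)M_Cz'$. The image of $\varphi$ thus has dimension $u$. By Lemma~\ref{lem:exp}, some unit $w$ satisfies $|M_Cz'|\ge|\Gamma\varphi(w)|\gtrsim|\varphi(w)|\gtrsim\sigma_u$.
\end{proof}

\subsection{The partial trace locates the scaling}

\begin{thm}\label{thm:pre}
Let $M=\sum_kA_k\otimes G_k^{s,\ell}$. Then $M$ is injective if and only if $A$ is feasible. In that case $\widehat Y=\ptr(M^TM)^{-1}$ satisfies
\[
\widehat Y\approx_\kappa Y_{\delta_0},\qquad\kappa=2^{(pm)^{O(1)}} .
\]
\end{thm}

\begin{proof}
Suppose that $\dim\sum_kA_kU<u=\dim U$. Then $M$ maps $U\otimes\R^\ell$ into a space of dimension at most $(u-1)s<u\ell$, so $M$ is not injective.

Now let $A$ be feasible, and let $(X,Y)=(X_{\delta_0},Y_{\delta_0})$, with normalized tuple $B$. The blow-up of $B$ is $M_B=(X^{1/2}\otimes I)M(Y^{1/2}\otimes I)$.

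\smallskip\noindent\emph{Upper bound.}
Lemma~\ref{lem:hall}(i) and Lemma~\ref{lem:inj}, with $C_k=B_k$ and $E=0$, show that $|z|\lesssim|M_Bz|$. Since $X\preceq I$, we get $|z|\lesssim|M(Y^{1/2}\otimes I)z|$. Hence $M$ is injective, and $(M^TM)^{-1}\preceq2^{s^{O(1)}}Y\otimes I$. Taking the partial trace gives $\widehat Y\preceq\kappa Y$.

\smallskip\noindent\emph{Lower bound.}
Fix a unit vector $y\in\R^d$. For $f\in\R^\ell$, put
\[
z=(X^{-1/2}\otimes I)\,M(M^TM)^{-1}(Y^{-1/2}y\otimes f)\in\R^p\otimes\R^s .
\]
The requirement $z\in\R^p\otimes\R^{\ell-\mu}$ imposes $2p\mu<\ell$ linear conditions on $f$, so some unit $f$ meets it. For this $f$,
\begin{equation}\label{eq:z}
M_B^Tz=y\otimes f,\qquad|(X^{1/2}\otimes I)z|^2\le y^TY^{-1/2}\widehat YY^{-1/2}y .
\end{equation}
For the inequality, note that its left-hand side is the value at $f$ of a positive quadratic form on $\R^\ell$ whose trace is the right-hand side.

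Put $C_k=(I-yy^T)B_k^T$ and $E=X^{1/2}$. The first part of \eqref{eq:z} gives $\bigl(\sum_kC_k\otimes G_k^{\ell,\ell-\mu}\bigr)z=0$. By Cauchy interlacing,
\[
\lambda_v\Bigl(\sum_kC_kP_VC_k^T\Bigr)\ge\lambda_{v+1}(\cB^*(P_V)),\qquad v=\dim V .
\]
So Lemma~\ref{lem:hall}(ii) verifies the hypothesis of Lemma~\ref{lem:inj}, and we obtain
\[
1=|M_B^Tz|\lesssim|z|\lesssim|(X^{1/2}\otimes I)z| .
\]
Since $y$ was arbitrary, \eqref{eq:z} gives $\widehat Y\succeq Y/\kappa$.
\end{proof}

\section{Computing a scaling}

\subsection{Rational square roots}

The arithmetic model has no square root operation. We avoid it because our positive definite matrices come as Gram matrices.

\begin{lem}\label{lem:sqrt}
Given a matrix $F$ of full row rank and $0<\xi<1$, one can compute a square matrix $R$ with $RR^T\approx_{1+\xi}FF^T$. This can be done in strongly polynomial time, with polynomial dependence on $\log(2/\xi)$. It can also be done in NC when $1/\xi$ is polynomially bounded.
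\end{lem}

\begin{proof}
Gram--Schmidt orthogonalization without normalization gives $F=UF'$, where $U$ is unit triangular and $F'$ has orthogonal rows $f_i$. The entries of $U$ are ratios of minors of $FF^T$. Determinants and inverses are computable in strongly polynomial time \cite{GLS} and in NC \cite{Ber}. If $F$ has $J$ columns, then $|f_i|/|f_i|_\infty\in[1,\sqrt J]$. Comparing squares, by binary search or by parallel search in this interval, we find $r_i$ with $r_i^2$ within a factor $1+\xi$ of $|f_i|^2$. Take $R=U\operatorname{diag}(r_i)$.
\end{proof}

We have $(M^TM)^{-1}=M^+(M^+)^T$, where $M^+=(M^TM)^{-1}M^T$. So $\widehat Y=FF^T$ for a matrix $F$ obtained by rearranging the entries of $M^+$. Likewise, $I+\cA(\widehat Y)$ is the Gram matrix of the rows of $[\,I,A_1F,\dots,A_mF\,]$. In the complex case we list real and imaginary parts as separate columns. Thus Lemma~\ref{lem:sqrt} provides $L_0$ and $R_0$ with
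\begin{equation}\label{eq:LR}
R_0R_0^T\approx_{1+\xi}\widehat Y,\qquad L_0^TL_0\approx_{1+\xi}(I+\cA(\widehat Y))^{-1}.
\end{equation}

\subsection{The strongly polynomial algorithm}\label{sec:strong}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
We may assume that $\eps\le1/d$. Put $\delta=\eps/8$.

\smallskip\noindent\emph{Step 1: Preconditioning.}
Form the matrix $M$ of Theorem~\ref{thm:pre}. If it is not injective, report that $A$ is infeasible. Otherwise compute $L_0,R_0$ as in \eqref{eq:LR}, with $\xi=1/2$, and put $A_k'=L_0A_kR_0$. By Theorem~\ref{thm:pre} and Lemma~\ref{lem:path}, the (unknown) matrices
\[
X'=L_0^{-T}X_\delta L_0^{-1},\qquad Y'=R_0^{-1}Y_\delta R_0^{-T}
\]
have their eigenvalues in $[1/K,K]$, where $K=2\kappa(\delta_0/\delta)^\gamma$. The number $K$ depends only on the dimensions and on $\eps$, and $\log K=(pm\log(2/\eps))^{O(1)}$. By \eqref{eq:dyson},
\begin{equation}\label{eq:prime}
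\cA'(Y')\preceq(X')^{-1},\qquad(1+\delta)(\cA')^*(X')=(Y')^{-1}.
\end{equation}
In particular, $\|A_k'\|\le K$.

\smallskip\noindent\emph{Step 2: Rounding.}
For a tuple $C$, with associated maps $\mathcal C$ and $\mathcal C^*$, put
\[
\psi(X,C)=\lambda_1\bigl(X^{1/2}\,\mathcal C(\mathcal C^*(X)^{-1})\,X^{1/2}\bigr).
\]
The tuple $X^{1/2}C_k\,\mathcal C^*(X)^{-1/2}$ has $\sum B_k^TB_k=I$ and $\|\sum B_kB_k^T\|=\psi(X,C)$. So our goal is to make $\psi(X,A')$ small. By \eqref{eq:prime}, $\psi(X',A')\le1+\delta$.

Let $\Omega=\{X:I/(2K)\preceq X\preceq2KI\}$. On $\Omega$, \eqref{eq:prime} gives $(\cA')^*(X)\succeq I/(4K^3)$. Hence $\psi$ is $(pmK)^{O(1)}$-Lipschitz in both arguments, for $X\in\Omega$ and $C$ within distance $(pmK)^{-O(1)}$ of $A'$. Round the entries of $A'$ to precision $\eps(pmK)^{-O(1)}$, obtaining a tuple $C$ with
\[
|\psi(X,C)-\psi(X,A')|\le\eps/16\qquad\text{on }\Omega .
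\]
The entries are bounded by $K$, so binary search does this with $O(\log(pmK/\eps))$ operations per entry.

\smallskip\noindent\emph{Step 3: A semidefinite program.}
The inequality $\psi(X,C)\le1+\eps/4$ is equivalent to
\[
\sum_kXC_k\,\mathcal C^*(X)^{-1}C_k^TX\preceq(1+\eps/4)X .
\]
By the Schur complement, this is in turn equivalent to
\[
\begin{pmatrix}(1+\eps/4)X&XC_1&\cdots&XC_m\\ C_1^TX&\mathcal C^*(X)&&\\ \vdots&&\ddots&\\ C_m^TX&&&\mathcal C^*(X)\end{pmatrix}\succeq0 ,
\]
which is linear in $X$. Its solutions in $\Omega$ form a bounded convex set with a polynomial-time separation oracle. The set contains a ball of radius $\eps(pmK)^{-O(1)}$ around $X'$. So the ellipsoid method \cite{GLS} finds a point $X$ in it, in time polynomial in $p$, $m$ and $\log(K/\eps)$. This point satisfies $\psi(X,A')\le1+\eps/2$.

Finally, approximate $X^{1/2}$ and $\mathcal C^*(X)^{-1/2}$ by rational matrices $L_1$ and $R_1$, to precision $\eps(pmK)^{-O(1)}$. If this precision and that of Step 2 are fine enough, then $(L_1L_0,R_0R_1)$ is an $\eps$-scaling of $A$.

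Step 1 consists of a bounded number of rounds of matrix products, determinants and searches, so it is strongly polynomial. Step 3 sees only numbers of $(pm\log(2/\eps))^{O(1)}$ bits. The theorem follows.
\end{proof}

\subsection{The parallel algorithm}

We use the following result of Haagerup and Thorbj{\o}rnsen \cite{HT}.

\begin{thm}[\cite{HT}]\label{thm:HT}
Let $Z_j$ be independent $h\times h$ matrices with independent centered complex Gaussian entries of variance $1/h$. Let $a_j$ be finitely many matrices of a common size, with $\sum_ja_j^*a_j=\rho I$ for some $\rho\ge1$, and $\sum_ja_ja_j^*\preceq I$. Then $S=\sum_ja_j\otimes Z_j$ satisfies
\[
\E\exp(-tS^*S)\preceq\exp\bigl(-(\sqrt\rho-1)^2t+(\rho+1)^2t^2/h\bigr)I,\qquad0\le t\le h/(2\rho).
\]
\end{thm}

The two hypotheses on the $a_j$ say that $\E S^*S=\rho I$ and $\E SS^*\preceq I$. Suppose that $\rho\le2$, that $h\ge16$, and that $S$ has $D$ columns. Taking $t=\sqrt h$ and applying Markov's inequality to the trace, we get
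\begin{equation}\label{eq:smin}
\Pr\bigl[\lambda_{\min}(S^*S)\le(\sqrt\rho-1)^2/2\bigr]\le D\exp\bigl(9-(\sqrt\rho-1)^2\sqrt h/2\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:par}]
Put $\delta=1/q$ and $\ell'=(1+\delta)\ell$. Let $(X,Y)=(X_\delta,Y_\delta)$, with normalized tuple $B$, and let $M_B=\sum_kB_k\otimes G_k$. Consider the Hermitian matrix
\[
H=\begin{pmatrix}X\otimes I&M_B\\ M_B^*&0\end{pmatrix}.
\]
When $M$ is injective, the lower right block of $H^{-1}$ is $-(Y^{-1/2}\otimes I)(M^*M)^{-1}(Y^{-1/2}\otimes I)$. The pair $(X,Y)$ is used only in the analysis.

\smallskip\noindent\emph{Step 1: With probability at least $0.9$, $\|H^{-1}\|\le\kappa_1=O(\gamma^2q^2)$.}
Put $\nu=1/(4\gamma)$ and $\delta_\pm=(1\pm\nu)\delta$. By Lemma~\ref{lem:path}, the pairs $(X_\pm,Y_\pm)$ at $\delta_\pm$ are within a factor $2$ of $(X,Y)$. Let $M_\pm$ be the blow-ups of their normalized tuples, by the same $G_k$. For the analysis, let $G_0$ be an independent $2\ell'\times\ell'$ complex Gaussian matrix with entries of variance $1/(2\ell')$, and put
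\[
S=\begin{pmatrix}M_+^*\\ X_+^{1/2}\otimes G_0\end{pmatrix}.
\]
By \eqref{eq:norm},
\[
\E M_-^*M_-=\frac{1+\delta}{1+\delta_-}I,\qquad\E M_-M_-^*\preceq I,\qquad\E S^*S=I,\qquad\E SS^*\preceq\frac{1+\delta}{1+\delta_+}I .
\]
Split the Gaussian matrices into square blocks of size $h=\ell/q$. Then \eqref{eq:smin} applies to $M_-$ and to a multiple of $S$, in both cases with $1+\nu\delta/2\le\rho\le2$. So, for $C$ large, with probability at least $0.9$ both matrices have least singular value $\Omega(\nu\delta)$, and also $\|G_0\|\le3$.

Now change coordinates from $(X_\pm,Y_\pm)$ to $(X,Y)$. This costs only constant factors. For $S$, substitute the vector $(X_+^{-1/2}X^{1/2}\otimes I)z$. We obtain, for some $\beta=\Omega(\nu\delta)$ with $\beta\le1$, and for all $w$ and $z$,
\[
|M_Bw|\ge\beta|w|,\qquad|M_B^*z|+|(X^{1/2}\otimes I)z|\ge\beta|z| .
\]
Suppose that $H(z,w)=(a,b)$. Put $r=|a|+|b|$, $e=|(X^{1/2}\otimes I)z|$ and $v=|z|+|w|$. The two inequalities give $\beta v\le r+2e$. Also $e^2=z^*a-b^*w\le rv$. Hence $v\le9r/\beta^2$, as claimed.

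\smallskip\noindent\emph{Step 2: The equations hold on average.}
For $0<\eta<1$, put $J=\operatorname{diag}(I,-I)$ and $Q=(H+\eta J)^{-1}$. The Hermitian part of $J(H+\eta J)$ is at least $\eta I$, so $\|Q\|\le1/\eta$ always. Define
\[
x=\tfrac1{\ell'}\ptr Q_{11},\qquad y=-\tfrac1\ell\ptr Q_{22}.
\]
Let $g$ be the $(i,j)$ entry of $G_k$, and let $E_{ij}$ be the corresponding matrix unit. Then
\[
\frac{\partial Q_{21}}{\partial\bar g}=-Q_{22}(B_k^T\otimes E_{ji})Q_{11},\qquad\frac{\partial Q_{12}}{\partial g}=-Q_{11}(B_k\otimes E_{ij})Q_{22}.
\]
Gaussian integration by parts, $\E[gF]=\frac1\ell\E[\partial F/\partial\bar g]$, and its conjugate give
\[
\E[M_BQ_{21}]=\E[(\cB(y)\otimes I)Q_{11}],\qquad\E[M_B^*Q_{12}]=-(1+\delta)\E[(\cB^*(x)\otimes I)Q_{22}] .
\]
Substitute these into the diagonal blocks of $(H+\eta J)Q=I$ and take normalized partial traces:
\begin{equation}\label{eq:avg}
\E\bigl[(X+\eta I+\cB(y))\,x\bigr]=I,\qquad\E\bigl[(\eta I+(1+\delta)\cB^*(x))\,y\bigr]=I .
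\end{equation}

We have $\sum_k\|B_k\|_F^2\le p$. So, in Frobenius norms, $Q$ is an $O(\sqrt p\,\eta^{-2})$-Lipschitz function of $(G_k)_k$, and $x,y$ are $O(\sqrt{p/\ell}\,\eta^{-2})$-Lipschitz. Put $\bar x=\E x$ and $\bar y=\E y$. These are real, since the $G_k$ are invariant in law under conjugation. The Gaussian Poincar\'e inequality, applied to each entry, gives
\[
\E\|x-\bar x\|_F^2+\E\|y-\bar y\|_F^2=O(\omega^2),\qquad\omega=p^{3/2}\eta^{-2}/\ell .
\]
Hence \eqref{eq:avg} holds for $\bar x,\bar y$ up to an error $O(\omega^2)$. Moreover, with probability at least $0.9$, the matrices $x,y$ are within $O(\omega)$ of $\bar x,\bar y$.

\smallskip\noindent\emph{Step 3: The equations hold for the sample.}
Assume that the events of Steps 1 and 2 both occur, and that $\xi:=\omega+\eta\kappa_1^2$ is a small multiple of $\kappa_1^{-3}$. Then $\|Q-H^{-1}\|=O(\eta\kappa_1^2)$. So $y_0=Y^{-1/2}\widehat YY^{-1/2}$ is within $O(\xi)$ of $\bar y$, and both $\bar x$ and $y_0$ have norm $O(\kappa_1)$. It follows that
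\[
(X+\cB(y_0))\,\bar x=I+O(\kappa_1\xi),\qquad(1+\delta)\cB^*(\bar x)\,y_0=I+O(\kappa_1\xi).
\]
The first relation gives $(X+\cB(y_0))^{-1}=\bar x+O(\kappa_1^2\xi)$. Therefore
\[
(1+\delta)\,\cB^*\bigl((X+\cB(y_0))^{-1}\bigr)\,y_0=I+O(\kappa_1^3\xi).
\]
Since $X+\cB(y_0)=X^{1/2}\widehat X^{-1}X^{1/2}$, the matrix on the left is similar to $(1+\delta)\widehat Y^{1/2}\cA^*(\widehat X)\widehat Y^{1/2}$.

Choose $\eta$ to be a small multiple of $\delta\kappa_1^{-5}$, and $C$ so large that $\omega\le\eta$. Then the eigenvalues of $\widehat Y^{1/2}\cA^*(\widehat X)\widehat Y^{1/2}$ lie within $2\delta\le\eps/4$ of $1$. Also $\widehat X^{1/2}\cA(\widehat Y)\widehat X^{1/2}\preceq I$, by the definition of $\widehat X$. This proves the first assertion.

\smallskip\noindent\emph{Implementation.}
Changing each $G_k$ by at most $\eta/m$ in norm changes $H$ by at most $\eta$, which Step 3 absorbs. So each Gaussian can be replaced by a rational multiple of a sum of polynomially many random signs, one sum for the real part and one for the imaginary part. By the Berry--Esseen theorem, these can be coupled to the Gaussians with any prescribed inverse polynomial expected error. Take $\ell$ to be a perfect square, compute $\widehat Y$ in NC \cite{Ber}, and output the pair \eqref{eq:LR} with accuracy $\eps/16$.
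\end{proof}

\subsection{Back to radial isotropy}

\begin{proof}[Proof of Corollary~\ref{cor:rad}]
We use a reduction in the style of \cite{GGOW18}. In case (a), $N$ is the common denominator. In case (b), take $N=\lceil2nd/\eps\rceil$. Put $r_i=\lceil Nc_i\rceil$, and let the rows of $C_i$ be the given basis of $V_i$.

Define a tuple from $(\R^d)^N$ to $\bigoplus_i(\R^{\dim V_i})^{r_i}$ as follows. For each $i\le n$, $\alpha\le r_i$ and $\beta\le N$, there is one matrix, which applies $C_i$ to the $\beta$-th input block and places the result in the output block $(i,\alpha)$.

This tuple is feasible. Indeed, let $U\subseteq(\R^d)^N$, and let $U'\subseteq\R^d$ be spanned by the blocks of the vectors of $U$. By \eqref{eq:bl}, the images of $U$ span a space of dimension $\sum_ir_i\dim(C_iU')\ge N\dim U'\ge\dim U$.

Compute a $\xi$-scaling $(L,R)$, with $\xi=\eps/(8d)$. Put $X=L^TL$ and $Y=RR^T$, and let $Z$ be the sum of the $N$ diagonal blocks of $Y$. Then $\cA(Y)$ is block diagonal, with blocks $C_iZC_i^T$. The second condition of Definition~\ref{def:op} gives $X\preceq(1+\xi)\cA(Y)^{-1}$. The first condition then gives
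\[
(1-\xi)Y^{-1}\preceq\cA^*(X)\preceq(1+\xi)\,I_N\otimes S,\qquad S=\sum_ir_iC_i^T(C_iZC_i^T)^{-1}C_i .
\]
Inverting and summing the diagonal blocks, we get $Z\succeq(1-2\xi)NS^{-1}$, that is, $S\succeq(1-2\xi)NZ^{-1}$.

The matrix $Z$ is a Gram matrix, so Lemma~\ref{lem:sqrt} provides $T$ with $T^TT\approx_{1+\xi}Z$. Since $P_{TV_i}=TC_i^T(C_iT^TTC_i^T)^{-1}C_iT^T$, we obtain
\[
\sum_i\frac{r_i}{N}P_{TV_i}\succeq(1-4\xi)I .
\]
Replacing $r_i/N$ by $c_i$ costs nothing in case (a), and at most $n/N$ in case (b). So $\sum_ic_iP_{TV_i}\succeq(1-\eps/d)I$. This sum has trace $d$, so it is within $\eps$ of $I$.
\end{proof}

Corollary~\ref{cor:cap} follows from a standard estimate, which we include in Appendix~\ref{app:cap}.

\appendix
\section{Additional proofs}

\subsection{The size of a Wronskian}\label{app:wr}

\begin{proof}[Proof of Lemma~\ref{lem:wr}]
Assume that $P^*>0$. For an $r$-subset $S$ of $\{0,\dots,D-1\}$, let $P_S$ be the corresponding minor, and let $\Sigma(S)$ be the sum of the elements of $S$. The function
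\[
\phi(x)=\max_S\bigl(\log|P_S|+x\Sigma(S)\bigr)
\]
is convex and piecewise linear, with integer slopes in $[0,D^2]$. Put $\Lambda=CD^3$, for a large constant $C$. There is an interval $[x_0-\Lambda,x_0+\Lambda]\subseteq[0,2(D^2+1)\Lambda]$ on which a single set $S$ attains the maximum. Put $t_0=\exp(x_0)\ge1$.

The span of the $f_i$ has a basis $g_i=t^i+\sum_{j\notin S}a_{ij}t^j$, for $i\in S$, and $\Wr(f)=\pm P_S\Wr(g)$. By Cramer's rule, $|a_{ij}|=|P_{(S\setminus\{i\})\cup\{j\}}/P_S|$. The maximality of $S$ gives $|a_{ij}|\exp(x(j-i))\le1$ throughout the interval. Since $j\ne i$, it follows that $|a_{ij}|t_0^{j-i}\le\exp(-\Lambda)$.

Hence, for $0\le k<r$, the number $t_0^{k-i}g_i^{(k)}(t_0)$ differs from the falling factorial $i(i-1)\cdots(i-k+1)$ by at most $D^{D+1}\exp(-\Lambda)$. The matrix of falling factorials has entries at most $D^D$. Its determinant is a Vandermonde determinant, and so a nonzero integer. For $C$ large, the perturbed determinant has absolute value at least $1/2$. Therefore
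\[
|\Wr(f)(t_0)|\ge\tfrac12|P_S|\,t_0^{\Sigma(S)-\binom r2}\ge\tfrac12P^*t_0^{-D^2},
\]
where we used $\phi(x_0)\ge\log P^*$. Since $\deg\Wr(f)<D^2$ and $\log t_0=O(D^5)$, the lemma follows.
\end{proof}

\subsection{From scaling to capacity}\label{app:cap}

\begin{proof}[Proof of Corollary~\ref{cor:cap}]
If $A$ is infeasible, which Theorem~\ref{thm:pre} detects in strongly polynomial time and in NC, then its capacity is $0$. (Take $Y=I+tP_U$ for a violating $U$, and let $t\to\infty$.) Otherwise let $(L,R)$ be a $\xi$-scaling, with $\xi<1/(2d)$, and put $B_k=LA_kR$. Then $\capa(B)=(\det L\det R)^2\capa(A)$, and $\capa(B)\le\det\cB(I)\le(1+\xi)^d$.

For the lower bound, fix $Y\succ0$, with eigenvalues $y_j$. In eigenbases of $\cB(Y)$ and $Y$, put $w_{ij}=\sum_k(B_k)_{ij}^2$. The row sums of $w$ are at most $1+\xi$, and its column sums are at least $1-\xi$. So, whenever $|S|+|J|-d\ge1$,
\[
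w(S,J)\ge(1-\xi)|J|-(1+\xi)(d-|S|)\ge(1-2d\xi)(|S|+|J|-d).
\]
By the max-flow min-cut theorem, $w$ dominates $1-2d\xi$ times a doubly stochastic matrix, entrywise. The inequality of arithmetic and geometric means gives
\[
\det\cB(Y)=\prod_i\sum_jw_{ij}y_j\ge(1-2d\xi)^d\det Y .
\]
Taking $\xi$ to be a small multiple of $\eps/d^2$, we may output $(\det L\det R)^{-2}$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGLOW} Z. Allen-Zhu, A. Garg, Y. Li, R. Oliveira and A. Wigderson, Operator scaling via geodesically convex optimization, invariant theory and polynomial identity testing, \emph{STOC} 2018.
\bibitem{AKS} S. Artstein-Avidan, H. Kaplan and M. Sharir, On radial isotropic position: Theory and algorithms, arXiv preprint, 2020.
\bibitem{Bar} F. Barthe, On a reverse form of the Brascamp--Lieb inequality, \emph{Invent. Math.} 134 (1998).
\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, The Brascamp--Lieb inequalities: Finiteness, structure and extremals, \emph{Geom. Funct. Anal.} 17 (2008).
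\bibitem{Ber} S. Berkowitz, On computing the determinant in small parallel time using a small number of processors, \emph{Inform. Process. Lett.} 18 (1984).
\bibitem{BFGOWW} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter and A. Wigderson, Towards a theory of non-commutative optimization, \emph{FOCS} 2019.
\bibitem{CGGRT} A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj and T. Thierauf, Bipartite matching is in NC, preprint, 2026.
\bibitem{DR} D. Dadush and A. Ramachandran, Strongly polynomial frame scaling to high precision, \emph{SODA} 2024.
\bibitem{DM} H. Derksen and V. Makam, Polynomial degree bounds for matrix semi-invariants, \emph{Adv. Math.} 310 (2017).
\bibitem{DTK} I. Diakonikolas, C. Tzamos and D. Kane, A strongly polynomial algorithm for approximate Forster transforms and its application to halfspace learning, \emph{STOC} 2023.
\bibitem{FG} M. Forbes and V. Guruswami, Dimension expanders via rank condensers, \emph{RANDOM} 2015.
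\bibitem{For} J. Forster, A linear lower bound on the unbounded error probabilistic communication complexity, \emph{J. Comput. System Sci.} 65 (2002).
\bibitem{GGOW18} A. Garg, L. Gurvits, R. Oliveira and A. Wigderson, Algorithmic and optimization aspects of Brascamp--Lieb inequalities, via operator scaling, \emph{Geom. Funct. Anal.} 28 (2018).
\bibitem{GGOW20} A. Garg, L. Gurvits, R. Oliveira and A. Wigderson, Operator scaling: Theory and applications, \emph{Found. Comput. Math.} 20 (2020).
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz and A. Schrijver, \emph{Geometric Algorithms and Combinatorial Optimization}, Springer, 1988.
\bibitem{GK} V. Guruswami and S. Kopparty, Explicit subspace designs, \emph{Combinatorica} 36 (2016).
\bibitem{Gur} L. Gurvits, Classical complexity and quantum entanglement, \emph{J. Comput. System Sci.} 69 (2004).
\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen, Random matrices and $K$-theory for exact $C^*$-algebras, \emph{Doc. Math.} 4 (1999), 341--450.
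\bibitem{HM} M. Hardt and A. Moitra, Algorithms and hardness for robust subspace recovery, \emph{COLT} 2013.
\bibitem{HKLM} M. Hopkins, D. Kane, S. Lovett and G. Mahajan, Point location and active learning: Learning halfspaces almost optimally, arXiv:2004.11380.
\bibitem{IQS} G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, Constructive non-commutative rank computation is in deterministic polynomial time, \emph{Comput. Complexity} 27 (2018).
\bibitem{JLT} A. Jambulapati, J. Li and K. Tian, Radial isotropic position via an implicit Newton's method, arXiv preprint, 2025.
\bibitem{LSW} N. Linial, A. Samorodnitsky and A. Wigderson, A deterministic strongly polynomial algorithm for matrix scaling and approximate permanents, \emph{Combinatorica} 20 (2000).
\bibitem{MS} T. Mai and R. Speicher, Fuglede--Kadison determinants of matrix-valued semicircular elements, arXiv preprint, 2024.
\end{thebibliography}

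\end{document}
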